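\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\opp}[1]{\overline{#1}}
\newcommand{\rn}[1]{\textsf{#1}}
\newcommand{\Climb}{\mathsf{Climb}}
\newcommand{\On}{\mathsf{On}}
\newcommand{\Off}{\mathsf{Off}}
\newcommand{\Tree}{\mathsf{Tree}}

\title{Linear Resolution Simulates Resolution\\ Quasi-Polynomially but not Polynomially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the transition systems that describe clause-learning SAT solvers, new clauses are produced by resolving one current clause with input and learnt clauses. If the conditions on the trail are dropped and the current clause is never reset, this mechanism is \emph{linear resolution}. Whether linear resolution polynomially simulates general resolution is a long-standing open question. We show that it does not. There are 6-CNF formulae with $N$ clauses that have regular resolution refutations of size $O(N)$, while all their linear refutations have length $N^{\Omega(\log N/\log\log N)}$. The bound persists if $N^{1-\varepsilon}$ resets are allowed, and it applies to the set-of-support strategy. We also show that the gap cannot be much larger: every resolution refutation of size $S$ in $n$ variables can be turned into a linear refutation of length $S^{O(\log n)}$. The simulation may pass through tautological clauses. The lower bound holds whether or not these are allowed.
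\end{abstract}

\section{Introduction}

Clause-learning SAT solvers are commonly specified as state transition systems \cite{NOT06,KG07}. Mari\'c and Jani\v{c}i\'c \cite{MJ11} built a hierarchy of such systems and verified their soundness, completeness and conditions for termination in Isabelle/HOL. Results of this kind tell us which rules can be restricted without losing correctness. They do not tell us what a restriction costs, that is, how much longer the shortest run becomes.

This paper determines the cost of a basic restriction on conflict analysis. In these systems, new clauses are produced in a single register, the conflict analysis clause. The rule \rn{conflict} loads a clause into the register, \rn{explain} resolves the register with a known clause, and \rn{learn} makes its content known. If the side conditions that refer to the trail are dropped, the three rules generate all resolution derivations. If the register is also loaded only once, they generate the \emph{linear resolution} derivations of Loveland \cite{Lov70} and Luckham \cite{Luc70}. Such a derivation is a single chain of clauses, each obtained by resolving its predecessor with an input clause or with an earlier member of the chain.

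Linear resolution has been known to be complete since 1970, but its efficiency has remained undetermined. The other classical refinements of resolution (tree-like, ordered, regular, negative and semantic resolution) are all exponentially weaker than general resolution \cite{BEGJ00,AJPU07,BP07}. For linear resolution, neither a separation nor a simulation has been known. The question was left open in the comparison of refinements by Buresh-Oppenheim and Pitassi \cite{BP07}, and again by Buss and Johannsen \cite{BJ16}.

We prove the following.
\begin{itemize}
\item Linear resolution does not polynomially simulate resolution, or even regular resolution. Explicit formulae with $N$ clauses and regular refutations of size $O(N)$ require linear refutations of length $N^{\Omega(\log N/\log\log N)}$ (Theorem~\ref{thm:sep}). The same bound holds if the register may be reloaded with learnt clauses at will, and with input clauses up to $N^{1-\varepsilon}$ times.

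\item Linear resolution simulates resolution with quasi-polynomial overhead: size $S$ in $n$ variables becomes length $S^{O(\log n)}$ (Theorem~\ref{thm:sim}). So there is no exponential separation, and our lower bound is optimal up to a factor $O(\log\log N)$ in the exponent.

\item Both bounds also hold for the set-of-support strategy of Wos, Robinson and Carson \cite{WRC65}.
\end{itemize}

Section~\ref{sec:background} gives the background and Section~\ref{sec:theory} fixes notation. Section~\ref{sec:system} presents the transition system. The simulation is proved in Section~\ref{sec:sim} and the separation in Section~\ref{sec:sep}; these two sections are independent of each other. Section~\ref{sec:related} discusses earlier work and the limits of the results, and Section~\ref{sec:concl} concludes.

\section{Background}
\label{sec:background}

\subsection{Conflict Analysis}

A solver starts conflict analysis from a clause that is false in its trail. It repeatedly resolves this clause with the reason for the propagation of one of its literals, learns the result, and backjumps. The next conflict then loads a new clause, which need not be related to the previous one. The trail only determines which resolution steps are available. With suitable decisions and restarts it costs at most a polynomial factor, since clause learning polynomially simulates resolution \cite{PD11,AFT11}. We therefore leave the trail out and study the effect of reloading the register.

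\subsection{Linear Resolution}

A proof system \emph{polynomially simulates} another if every refutation in the second can be replaced by a refutation of the same formula in the first that is at most polynomially larger.

Linear resolution may reuse every clause it has derived, so its refutations are not tree-like. Its limitation is that it can never put the current clause aside. To begin work on an unrelated lemma, it must first resolve away the literals it holds, and each such step may bring in others.

The limitation is easily circumvented. Linear resolution becomes as strong as resolution if the chain may be restarted, or if suitable tautological clauses are added to the input \cite{BP07,BJ16}. It also simulates tree-like resolution, and it has short refutations of formulae that are hard for regular resolution \cite{BJ16}. None of these results is needed in our proofs.

\section{Underlying Theory}
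\label{sec:theory}

Logarithms are to base 2.

\begin{defi}[Clauses and formulae]
A \emph{literal} is a variable or a negated variable, and $\opp{l}$ is the opposite of the literal $l$. A \emph{clause} is a finite set of literals, often written as a disjunction. The empty clause is $\Box$. A clause is \emph{tautological} if it contains two opposite literals. A \emph{formula} $F$ is a finite set of clauses, called its \emph{input clauses}. A \emph{valuation} assigns a truth value to every variable.
\end{defi}

\begin{defi}[Resolvent]
If $l\in C$ and $\opp{l}\in D$, the \emph{resolvent} of $C$ and $D$ over $l$ is
\[
R=(C\setminus\{l\})\cup(D\setminus\{\opp{l}\}).
\]
In particular, $C\subseteq R\cup\{l\}$ and $D\subseteq R\cup\{\opp{l}\}$.
\end{defi}

\begin{defi}[Resolution refutation]
A \emph{resolution refutation} of $F$ is a finite directed acyclic graph with a single root, in which every node $w$ carries a clause $C_w$. Leaves carry input clauses and the root carries $\Box$. Every inner node $w$ has two children and a \emph{pivot} variable $x$. The clause of one child contains $x$, the clause of the other contains $\opp{x}$, and $C_w$ is their resolvent over $x$. The \emph{size} of the refutation is its number of nodes. It is \emph{regular} if no pivot occurs twice on a path.
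\end{defi}

As usual, we assume that a resolution refutation contains no tautological clause, since such clauses can be removed without increasing the size. A node $u$ lies \emph{under} $w$ if there is a path, possibly empty, from $w$ to $u$. Every literal of $C_w$ occurs in some leaf under $w$.

\section{Conflict Analysis without a Trail}
\label{sec:system}

\subsection{States and Rules}

The input formula $F$ is a parameter of the system.

\begin{defi}[State]
A state is a pair $(L,C)$, where $L$ is a set of \emph{learnt clauses} and $C\in L$ is the \emph{current clause}. The \emph{initial states} are the pairs $(\{C\},C)$ with $C\in F$. A state is \emph{rejecting} if its current clause is $\Box$.
\end{defi}

\begin{defi}[Transition rules]
\[
\begin{array}{lcl}
\rn{explain}\ (L_1,C_1)\ (L_2,C_2) &\text{iff}& C_2\text{ is a resolvent of }C_1\text{ and some }D\in F\cup L_1,\\
&&\text{and } L_2=L_1\cup\{C_2\};\\[1mm]
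\rn{recall}\ (L_1,C_1)\ (L_2,C_2) &\text{iff}& C_2\in L_1\text{ and }L_2=L_1;\\[1mm]
\rn{reset}\ (L_1,C_1)\ (L_2,C_2) &\text{iff}& C_2\in F\text{ and }L_2=L_1\cup\{C_2\}.
\end{array}
\]
\end{defi}

Learning is built into the rules. The rules \rn{recall} and \rn{reset} are the two ways in which \rn{conflict} can load the register. Current clauses may be tautological.

\begin{defi}[Runs]
A \emph{run} is a finite sequence of states, beginning with an initial state, in which each further state is obtained from the previous one by a rule. Its \emph{length} is its number of states, and it is \emph{refuting} if its last state is rejecting. Its \emph{start clauses} are the initial current clause and the clauses loaded by \rn{reset}.

A \emph{linear refutation} is a refuting run that uses only \rn{explain}. A \emph{set-of-support refutation} with support $T\subseteq F$ is a refuting run whose start clauses all belong to $T$.
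\end{defi}

\begin{exa}
Let $F=\{x\vee y,\ \opp{x}\vee y,\ x\vee\opp{y},\ \opp{x}\vee\opp{y}\}$. The following is a linear refutation of length 5.
\begin{center}
\begin{tabular}{l|l}
rule & current clause\\ \hline
 & $x\vee y$\\
\rn{explain} with the input clause $\opp{x}\vee y$ & $y$\\
\rn{explain} with the input clause $x\vee\opp{y}$ & $x$\\
\rn{explain} with the input clause $\opp{x}\vee\opp{y}$ & $\opp{y}$\\
\rn{explain} with the learnt clause $y$ & $\Box$
\end{tabular}
\end{center}
\end{exa}

\subsection{Properties}

Every learnt clause is a consequence of $F$, so the system is sound. With all three rules it is just resolution. Indeed, a resolution refutation of size $S$ gives a refuting run of length at most $2S$: process the inner nodes from the leaves upwards, and for each of them load the clause of one child and apply \rn{explain}.

Two further facts will be used. A learnt clause stays learnt, and a run learns at most as many clauses as it has states.

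\section{Simulation of Resolution}
\label{sec:sim}

In this section we fix a resolution refutation $\Pi$ of $F$, of size $S$ and with $n\ge1$ variables. Only the rule \rn{explain} is used.

The idea is to tolerate a set of superfluous literals in the current clause. If all literals of a subderivation of $\Pi$ are tolerated, that subderivation need not be simulated. The tolerated literals can afterwards be removed one by one, until only the conclusion of the subderivation is left. This moves the current clause to a new place in $\Pi$, and so replaces \rn{reset}. We use minimal subderivations that contain more than half of the literals, so that both phases reduce to problems of half the size.

\subsection{Tolerated Literals}

\begin{defi}[$\mu$]
For a node $w$ and a set $X$ of literals, $\mu(w,X)$ is the number of literals outside $X$ that occur in the clause of some node under $w$.
\end{defi}

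The value $\mu(w,X)$ does not increase if $X$ is enlarged or if $w$ is replaced by a node under it. We say that the current clause \emph{can be brought into $X$ in $t$ steps} if at most $t$ applications of \rn{explain} lead to a current clause that is a subset of $X$.

\begin{defi}[$\Climb$]
$\Climb(m,t)$ is the following statement. Let $v$ be a node and let $X\supseteq C_v$ be a set of literals with $\mu(v,X)\le m$. In every state whose current clause is a subset of $X\cup C_u$ for some node $u$ under $v$, the current clause can be brought into $X$ in $t$ steps.
\end{defi}

$\Climb(0,0)$ holds, because $\mu(v,X)=0$ implies $C_u\subseteq X$.

\subsection{Properties}

The first lemma lets us use a clause of $\Pi$ as if it were already learnt.

\begin{lem}
\label{lem:remove}
Assume $\Climb(m,t)$. Let $w$ be a node, let $l\in C_w$, and let $Y\supseteq C_w\setminus\{l\}$ satisfy $\mu(w,Y)\le m$. If the current clause is a subset of $Y\cup\{\opp{l}\}$, it can be brought into $Y$ in $t+2$ steps.
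\end{lem}

\begin{proof}
Let $K$ be the current clause. If $K\subseteq Y$ there is nothing to do, so assume $\opp{l}\in K$. Choose a leaf $u$ under $w$ with $l\in C_u$, and resolve $K$ with the input clause $C_u$ over $\opp{l}$. The result is a subset of $Y\cup C_u$.

Apply $\Climb(m,t)$ to $w$ and the set $Y\cup\{l\}$. After at most $t$ further steps, the current clause $K'$ is a subset of $Y\cup\{l\}$. If $l\in K'$, resolve $K'$ over $l$ with the learnt clause $K$. The result lies in $Y$, since $K\setminus\{\opp{l}\}\subseteq Y$.
\end{proof}

For the next two lemmas, let $m\ge1$ and $m'=\lfloor m/2\rfloor$, and assume $\Climb(m',t)$. Fix a node $v$ and a set $X\supseteq C_v$ with $\mu(v,X)\le m$. A node $w$ under $v$ is \emph{small} if $\mu(w,X)\le m'$, and \emph{large} otherwise. A \emph{seed} is a large node with no large child. All nodes under a seed, other than the seed itself, are small.

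\begin{lem}
\label{lem:jump}
Let $p$ be a seed. If the current clause is a subset of $X\cup C_u$ for some node $u$ under $v$, it can be brought into $X\cup C_p$ in $(2S+1)(t+2)$ steps.
\end{lem}

\begin{proof}
Let $B$ be the set of literals that occur under $p$. Since $p$ is large,
\[
\mu(v,X\cup B)\le m-(m'+1)\le m'.
\]
By $\Climb(m',t)$, the current clause can be brought into $X\cup B$ in $t$ steps.

List the inner nodes under $p$ as $w_1,\dots,w_k$, with every node before its children. (If $p$ is a leaf, then $k=0$.) Let $x_j$ be the pivot of $w_j$, and put
\[
Y_0=X\cup C_p,\qquad Y_j=Y_{j-1}\cup\{x_j,\opp{x_j}\}.
\]
The clause of a child of $w_j$ is a subset of $C_{w_j}\cup\{x_j,\opp{x_j}\}$. By induction on $j$, it follows that $C_{w_j}\subseteq Y_{j-1}$ and that the clauses of both children of $w_j$ lie in $Y_j$. Hence $X\cup B\subseteq Y_k$.

Suppose that the current clause lies in $Y_j$, with $j\ge1$. Both children of $w_j$ are small, and $X\subseteq Y_{j-1}$, so Lemma~\ref{lem:remove} is available for both. Apply it first to the child that contains $\opp{x_j}$, with $l=\opp{x_j}$ and $Y=Y_{j-1}\cup\{\opp{x_j}\}$. Then apply it to the child that contains $x_j$, with $l=x_j$ and $Y=Y_{j-1}$. This brings the current clause into $Y_{j-1}$ in $2(t+2)$ steps. Doing so for $j=k,\dots,1$, where $k\le S$, brings it into $Y_0$.
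\end{proof}

\begin{lem}
\label{lem:climb}
If the current clause is a subset of $X\cup C_u$ for some node $u$ under $v$, it can be brought into $X$ in $4S^2(t+2)$ steps. Consequently, $\Climb(\lfloor m/2\rfloor,t)$ implies $\Climb(m,4S^2(t+2))$.
\end{lem}

\begin{proof}
If $v$ is small, $\Climb(m',t)$ applies directly. Assume that $v$ is large.

Let $w$ be an inner node under $v$, let $c$ be a child of $w$, and let $l$ be the pivot literal of $w$ that belongs to $C_c$. Say that $c$ is \emph{ready at $w$} if $c$ is small, or if some learnt clause $D$ satisfies
\[
l\in D\subseteq X\cup C_w\cup\{l\}.
\]
A child that is ready stays ready.

We make repeated \emph{attempts}. Each attempt begins by choosing a path of large nodes from $v$ down to a seed $p$. At a large node $w$ that is not a seed, the path continues to a large child whose sibling is ready at $w$, if there is one, and to any large child otherwise. The second alternative arises only if neither child is ready at $w$. Indeed, if one child is small, then the other is large and has a ready sibling. If both are large and one is ready, the other can be taken.

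By Lemma~\ref{lem:jump}, bring the current clause into $X\cup C_p$. Then follow the path upwards. Suppose that the current clause $K$ lies in $X\cup C_c$, where $c\ne v$ is on the path. Let $w$ be the node preceding $c$ on the path, let $c'$ be the other child of $w$, and let $l$ be the pivot literal of $w$ in $C_c$. Then $K\subseteq X\cup C_w\cup\{l\}$, and there are four cases.
\begin{enumerate}
\item $l\notin K$. Then $K\subseteq X\cup C_w$ already.
\item $l\in K$ and $c'$ is small. Lemma~\ref{lem:remove}, applied to $c'$, $\opp{l}$ and $Y=X\cup C_w$, brings the current clause into $X\cup C_w$ in $t+2$ steps.
\item $l\in K$ and $c'$ is large and ready at $w$. Resolving $K$ over $l$ with the learnt clause that witnesses this brings the current clause into $X\cup C_w$.
\item $l\in K$ and $c'$ is not ready at $w$. The attempt \emph{fails at $w$}, and we begin a new one. This is possible, since $K\subseteq X\cup C_c$ and $c$ lies under $v$.
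\end{enumerate}
If an attempt fails at $w$, then neither child was ready at $w$ when the path was chosen. From now on $c$ is ready at $w$, as witnessed by $K$. So each inner node causes at most one failure, and there are at most $S$ attempts.

An attempt that does not fail brings the current clause into $X\cup C_v=X$. Each attempt takes at most $(2S+1)(t+2)+S(t+2)\le4S(t+2)$ steps.
\end{proof}

\begin{thm}[Simulation]
\label{thm:sim}
Let $\Pi$ be a resolution refutation of $F$ of size $S$ with $n\ge1$ variables, and let $C$ be the clause of any leaf of $\Pi$. Then $F$ has a linear refutation with start clause $C$ and length at most
\[
2\,(5S^2)^{\log n+2}.
\]
\end{thm}

\begin{proof}
Put $t_0=0$ and $t_{i+1}=4S^2(t_i+2)$. By Lemma~\ref{lem:climb} and induction, $\Climb(2^i-1,t_i)$ holds for all $i$. Also $t_{i+1}+2\le5S^2(t_i+2)$, so $t_i+2\le2(5S^2)^i$.

Take $i=\lfloor\log n\rfloor+2$, so that $2^i-1\ge2n$. Apply $\Climb(2^i-1,t_i)$ to the root of $\Pi$, the set $X=\emptyset$ and the initial state $(\{C\},C)$. The current clause becomes empty after at most $t_i$ steps.
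\end{proof}

\begin{cor}
\label{cor:sos}
If $F$ has a resolution refutation of size $S$ with $n\ge2$ variables, and $F\setminus T$ is satisfiable, then $F$ has a set-of-support refutation with support $T$ of length $S^{O(\log n)}$.
\end{cor}

\begin{proof}
Some leaf of the refutation carries a clause of $T$. Apply Theorem~\ref{thm:sim} to that leaf.
\end{proof}

\section{Separation from Resolution}
\label{sec:sep}

\subsection{Formulae}

Consider a complete binary tree. Our formulae state that the root is on, that every inner vertex that is on has a child that is on, and that all leaves are off. The status of a vertex is stored in one of $W$ variables, chosen by a selector.

\begin{defi}[$\Tree(d,W)$]
Every vertex $v$ of the complete binary tree of depth $d\ge1$ has a \emph{block} of variables: $s_{v,p}$ and $y_{v,p}$ for $1\le p\le W$, and $o_{v,p}$ for $0\le p\le W$. Write
\[
\On(v,p)=\opp{s_{v,p}}\vee y_{v,p},\qquad \Off(v,p)=\opp{s_{v,p}}\vee\opp{y_{v,p}}.
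\]
The formula $\Tree(d,W)$ consists of the following clauses, for all $p,q,q'\in\{1,\dots,W\}$.
\begin{center}
\begin{tabular}{lll}
selection clauses & $o_{v,0}$,\quad $\opp{o_{v,p-1}}\vee s_{v,p}\vee o_{v,p}$,\quad $\opp{o_{v,W}}$ & for every vertex $v$\\
root clauses & $\On(v,p)$ & for the root $v$\\
inner clauses of $v$ & $\Off(v,p)\vee\On(v',q)\vee\On(v'',q')$ & for $v$ with children $v',v''$\\
leaf clauses & $\Off(v,p)$ & for every leaf $v$
\end{tabular}
\end{center}
\end{defi}

This is a 6-CNF formula with $\Theta(2^dW^3)$ clauses.

\begin{lem}
\label{lem:upper}
$\Tree(d,W)$ has a regular resolution refutation of size $O(2^dW^3)$.
\end{lem}

\begin{proof}
Let $E$ be a clause with no variable in the block of $v$. From the clauses $E\vee\opp{s_{v,p}}$, for $1\le p\le W$, we can derive $E$ in $O(W)$ steps. First resolve on $s_{v,p}$ to obtain $E\vee\opp{o_{v,p-1}}\vee o_{v,p}$ for each $p$. Then chain these clauses, beginning with $o_{v,0}$ and ending with $\opp{o_{v,W}}$. Call this \emph{eliminating $v$}.

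We derive $\Off(v,p)$ for all $v$ and $p$, from the leaves upwards. Let $v$ have children $v'$ and $v''$. Resolve the inner clauses of $v$ with the clauses $\Off(v'',q')$ on $y_{v'',q'}$, and eliminate $v''$. This gives $\Off(v,p)\vee\On(v',q)$ for all $p$ and $q$. Resolve these with $\Off(v',q)$ on $y_{v',q}$, and eliminate $v'$. The cost is $O(W^3)$ steps per vertex. Finally, resolve with the root clauses on the $y$-variables of the root, and eliminate the root.

The derivation of $\Off(v,p)$ resolves only on variables of proper descendants of $v$. So a path in the refutation passes through each block at most once, and within a block it repeats no pivot.
\end{proof}

\subsection{Positions}

The lower bound is easiest to picture by reading a run backwards, as a game in which an adversary must keep a learnt clause false. In general resolution, he loses as soon as he falsifies an input clause. Here he loses only at a start clause. He can therefore abandon subtrees that contain no start clause and let the prover do anything inside them. We show that the prover must then either remember selected variables at many levels of the tree, or keep information about many abandoned subtrees. A short run can do neither. The proof below states this in forward form, as an invariant.

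Fix integers $a\ge1$ and $r\ge256$, and put
\[
g=\lceil3\log r\rceil,\qquad h=2^{g-3},\qquad d=a+rg,\qquad W=2^{2rg+1},\qquad F=\Tree(d,W).
\]
Since $r\ge8g$, we have $h\ge r^3/8\ge r^2g$. Also fix a vertex $\rho$ of depth $a$. A vertex is \emph{below} $v$ if it is a proper descendant of $v$. Fewer than $2^{rg+1}$ vertices are below $\rho$.

\begin{defi}[Hubs, bands and exits]
For $0\le i\le r$, the \emph{hubs of level $i$} are the vertices at distance $ig$ from $\rho$ in the subtree rooted at $\rho$. Let $v$ be a hub of level less than $r$. Its \emph{band} consists of the vertices below $v$ at distance at most $g$. Its \emph{exits} are the $2^g$ hubs in its band. They form $2^{g-1}$ pairs of siblings.
\end{defi}

We make the following random choices, uniformly and independently.
\begin{itemize}
\item For every vertex $u$, choose an index $p_u\in\{1,\dots,W\}$. The variable $y_{u,p_u}$ is the \emph{key} of $u$.
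\item For every vertex $u$ and every $p\ne p_u$, choose a truth value for $y_{u,p}$.
\item In every pair of sibling exits, \emph{mark} exactly one.
\end{itemize}
Set $s_{u,p}$ to true exactly when $p=p_u$, and $o_{u,p}$ to true exactly when $p<p_u$. This satisfies the selection clauses. Every variable other than a key now has a fixed value.

\begin{defi}[Positions and zones]
For a vertex $v$, let $P_v$ be the path from the root to $v$, including both ends. A \emph{position} is a hub $v$ of level less than $r$ such that all hubs on $P_v$ other than $\rho$ are marked. For a position $v$:
\begin{itemize}
\item $\alpha_v$ is the valuation that extends the fixed values by making the key of $u$ true exactly when $u\in P_v$;
\item the \emph{zone} $Z_v$ is the set of vertices below some marked exit $c\notin P_v$ of some hub on $P_v$ (this hub may be $v$ itself).
\end{itemize}
A variable or literal is \emph{in} $Z_v$ if it belongs to the block of a vertex of $Z_v$.
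\end{defi}

The zone is the abandoned part of the tree. It is closed under taking descendants, and all its vertices are below $\rho$. Three further facts follow directly from the definitions.
\begin{enumerate}
\item[(P1)] The only input clause that is false in $\alpha_v$ is an inner clause of $v$. It contains the keys of both children of $v$.
\item[(P2)] If a position $c$ is an exit of the position $v$, then $Z_c\subseteq Z_v$, and all vertices of $Z_v\setminus Z_c$ are below $c$.
\item[(P3)] $Z_v$ contains no vertex from the band of a hub on $P_v$, and no vertex below an unmarked exit of $v$.
\end{enumerate}

\subsection{Exceptional Clauses}

\begin{defi}[Exceptional clause]
A clause $C$ \emph{contradicts} a vertex $u$ if it contains a true literal on a variable of the block of $u$ other than the key. It \emph{pins} $u$ if it contains a literal on the key of $u$ and does not contradict $u$. The clause $C$ is \emph{exceptional} if one of the following holds.
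\begin{enumerate}
\item[(E1)] $C$ pins at least $r-1$ vertices below $\rho$.
\item[(E2)] For some hub $v$ of level less than $r$, at least $h$ exits of $v$ have below them a vertex that $C$ contradicts, and all such exits of $v$ are marked.
\end{enumerate}
\end{defi}

\begin{lem}
\label{lem:rare}
Any fixed clause is exceptional with probability at most $2^{1-r(r-1)g}$.
\end{lem}

\begin{proof}
Suppose that $C$ has literals on exactly $b$ of the variables $y_{u,p}$ of a vertex $u$. The key of $u$ is one of these with probability $b/W$. Given which one it is, each of the other $b-1$ variables yields a true literal of $C$ with probability at least $1/2$, independently. So $C$ pins $u$ with probability at most $b\,2^{1-b}/W\le1/W$. These events are independent for different vertices. Hence (E1) has probability at most
\[
\bigl(2^{rg+1}/W\bigr)^{r-1}=2^{-r(r-1)g}.
\]

For (E2), fix a hub $v$ and all random choices except the marks. The set of exits of $v$ with a contradicted vertex below them is then determined. If it has at least $h$ elements, they are all marked with probability at most $2^{-h}$. There are fewer than $2^{rg}$ hubs of level less than $r$. So (E2) has probability at most $2^{rg-h}\le2^{-r(r-1)g}$.
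\end{proof}

\subsection{Invariant}

In this subsection the random choices are fixed.

\begin{defi}[Open clause]
A clause $C$ is \emph{open at} a position $v$ if
\begin{enumerate}
\item[(O1)] every literal of $C$ that is not in $Z_v$ is false in $\alpha_v$, and
\item[(O2)] $C$ has no literal on the key of a vertex in the band of $v$.
\end{enumerate}
It is \emph{open} if it is open at some position.
\end{defi}

A subset of a clause that is open at $v$ is open at $v$. The empty clause is open at $\rho$. The invariant of a short run will be that \emph{no learnt clause is open}.

\begin{lem}
\label{lem:input}
If an input clause is open at $v$, then all its variables are in $Z_v$.
\end{lem}

\begin{proof}
Let $A$ be an input clause that is open at $v$ and has a variable outside $Z_v$. By (P1) and (O2), $A$ has a literal that is true in $\alpha_v$. By (O1), this literal is in $Z_v$. So $A$ has variables both inside and outside the zone.

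It follows that $A$ is an inner clause of a vertex $c\notin Z_v$ that has a child in $Z_v$. Such a vertex $c$ is a marked exit that is not on $P_v$, so its key is false in $\alpha_v$. The clause $A$ includes $\Off(c,p)$ for some $p$, and $\Off(c,p)$ is true in $\alpha_v$. Thus $A$ has a true literal outside $Z_v$, contrary to (O1).
\end{proof}

\begin{lem}
\label{lem:extend}
Let $C$ be open and not exceptional. Then there is a position $v$ with the following property. For every literal $l$ that is in $Z_v$ or false in $\alpha_v$, the clause $C\cup\{l\}$ is open at some position $c$ with $Z_c\subseteq Z_v$.
\end{lem}

\begin{proof}
Let $v$ be a position of least level at which $C$ is open, and let $i$ be its level. We first show that $i\le r-2$.

Let $u\ne v$ be a hub on $P_v$. Then $u$ is a position, and $Z_v\subseteq Z_u$ by (P2). The valuations $\alpha_u$ and $\alpha_v$ differ only on the keys of the vertices of $P_v$ below $u$. Each of these vertices is in the band of $u$ or in $Z_u$. So if $C$ had no literal on a key from the band of $u$, it would be open at $u$, contrary to the choice of $v$.

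Hence $C$ has a literal on the key of some vertex in the band of $u$. By (P3) and (O1), $C$ does not contradict this vertex, so it pins it. There are $i$ such hubs $u$, and their bands are disjoint. Since (E1) fails, $i\le r-2$.

Now let $l$ be in $Z_v$ or false in $\alpha_v$. Then $C\cup\{l\}$ satisfies (O1) at $v$. It also satisfies (O2), and we can take $c=v$, unless $l$ is a literal on the key of a vertex $u$ in the band of $v$. Assume this remaining case, and let $v'$ be the child of $v$ whose subtree does not contain $u$.

By (P3) and (O1), $C$ contradicts no vertex below an unmarked exit of $v$. Since (E2) fails, fewer than $h$ exits of $v$ have a contradicted vertex below them. Since (E1) fails, fewer than $r\le h$ exits of $v$ have a pinned vertex below them. But $2^{g-2}=2h$ marked exits of $v$ are below $v'$. So one of these, say $c$, has neither a contradicted nor a pinned vertex below it. This means:
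\begin{equation}
\label{eq:clean}
\text{every literal of $C$ in a block below $c$ is on a variable other than a key, and is false.}
\end{equation}

The hub $c$ is marked and has level $i+1<r$, so it is a position. By (P2), $Z_c\subseteq Z_v$. We check that $C\cup\{l\}$ is open at $c$.

The band of $c$ is below $c$, and $u$ is not. So (O2) follows from \eqref{eq:clean}.

For (O1), take a literal of $C\cup\{l\}$ that is not in $Z_c$. If it is in a block below $c$, it is false by \eqref{eq:clean}. Otherwise it is not in $Z_v$, by (P2), and so it is false in $\alpha_v$. The valuations $\alpha_v$ and $\alpha_c$ differ only on the keys of the path from $v'$ to $c$. These keys belong to the band of $v$, so they do not occur in $C$. They also differ from the key of $u$. Hence the literal is false in $\alpha_c$.
\end{proof}

\begin{lem}
\label{lem:preserve}
Let $R$ be the resolvent of $C$ and $D$ over $l$. Suppose that
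\begin{enumerate}
\item $C$ is not open,
\item $D$ is an input clause or is not open, and
\item $R$ is not exceptional.
\end{enumerate}
Then $R$ is not open.
\end{lem}

\begin{proof}
Suppose that $R$ is open, and let $v$ be the position that Lemma~\ref{lem:extend} gives for $R$. If $l$ is in $Z_v$ or false in $\alpha_v$, then $R\cup\{l\}$ is open. So is its subset $C$, a contradiction.

Hence $l$ is not in $Z_v$, and $\opp{l}$ is false in $\alpha_v$. Then $R\cup\{\opp{l}\}$, and with it $D$, is open at a position $c$ with $Z_c\subseteq Z_v$. Therefore $D$ is an input clause. By Lemma~\ref{lem:input}, all its variables are in $Z_v$. This is impossible, because $\opp{l}\in D$.
\end{proof}

\subsection{Lower Bound}

\begin{lem}
\label{lem:lower}
Consider a refuting run for $F$. Suppose that for some vertex $\rho$ of depth $a$, no start clause has all its variables in blocks below $\rho$. Then the run has length at least $2^{r(r-1)g-1}$.
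\end{lem}

\begin{proof}
Suppose that the run is shorter, and make the random choices for this $\rho$. By Lemma~\ref{lem:rare} and the union bound, they can be fixed so that no clause learnt during the run is exceptional.

We show by induction along the run that no learnt clause is open. A start clause is not open, by Lemma~\ref{lem:input}, since every zone is below $\rho$. This covers the initial state and the rule \rn{reset}. The rule \rn{recall} learns nothing. The rule \rn{explain} preserves the invariant by Lemma~\ref{lem:preserve}.

But the run learns $\Box$, which is open.
\end{proof}

\begin{thm}[Separation]
\label{thm:sep}
For every fixed $\varepsilon\in(0,1)$ there is an infinite family of unsatisfiable 6-CNF formulae $F$ such that, with $N$ the number of clauses of $F$:
\begin{enumerate}
\item $F$ has a regular resolution refutation of size $O(N)$.
\item Every refuting run with at most $N^{1-\varepsilon}$ start clauses has length $N^{\Omega(\log N/\log\log N)}$. In particular, this holds for every linear refutation.
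\item There is a set $T\subseteq F$ such that $F\setminus T$ is satisfiable and every set-of-support refutation with support $T$ has length $N^{\Omega(\log N/\log\log N)}$.
\end{enumerate}
\end{thm}

\begin{proof}
For large $r$, take the formula $F$ above with $a=\lceil7rg/\varepsilon\rceil$. Part 1 is Lemma~\ref{lem:upper}.

We have $N=\Theta(2^{a+7rg})$. Hence $\log N=\Theta(rg)=\Theta(r\log r)$, and $r=\Theta(\log N/\log\log N)$. The bound of Lemma~\ref{lem:lower} is therefore
\[
2^{r(r-1)g-1}=N^{\Omega(r)}=N^{\Omega(\log N/\log\log N)}.
\]

For part 2, note that $\log N\le(1+\varepsilon)a+O(1)$, so $N^{1-\varepsilon}<2^a$ for large $r$. The $2^a$ vertices of depth $a$ have disjoint subtrees, and input clauses are nonempty. So each start clause rules out at most one choice of $\rho$, and some choice satisfies the hypothesis of Lemma~\ref{lem:lower}.

For part 3, let $T$ be the set of root clauses. Any choice of the fixed values, with all keys false, satisfies $F\setminus T$. Every vertex $\rho$ of depth $a$ satisfies the hypothesis of Lemma~\ref{lem:lower}.
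\end{proof}

The bound clearly survives any further restriction on the runs, such as a ban on tautological clauses. It also survives a rule that adds literals to the current clause, because a superset of a clause that is not open is not open.

\section{Related Work and Discussions}
\label{sec:related}

The closest earlier work is that of Buresh-Oppenheim and Pitassi \cite{BP07} and of Buss and Johannsen \cite{BJ16}. Their simulations of resolution change either the formula or the proof system, by adding tautological input clauses or restarts. Theorem~\ref{thm:sep} shows that a polynomial simulation needs some such change, and that the number of resets may have to be almost linear in the size of the formula. Theorem~\ref{thm:sim} shows that a quasi-polynomial simulation needs none. Buss and Johannsen proved that regular resolution does not polynomially simulate linear resolution. By Theorem~\ref{thm:sep}, the two systems are incomparable.

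Several ingredients of the simulation are known. The last step of Lemma~\ref{lem:remove} closes a subgoal by resolving with the clause that opened it. This is the usual ancestor step in completeness proofs for linear resolution. Following one path of a refutation upwards, with earlier lemmas as side clauses, is the natural way to simulate resolution when restarts are available. Choosing a minimal subderivation that holds more than half of a measure is the balancing argument familiar from formula depth reduction \cite{Bre74}. The new step is Lemma~\ref{lem:jump}, which obtains the effect of a restart by tolerating all literals of that subderivation and then removing them.

The formulae of Section~\ref{sec:sep} are pebbling formulae on a tree \cite{RM99,BW01}, composed with an indexing gadget. Using a random selection to turn width into size is a standard device \cite{DR03,GGKS20}. So is the view of a refutation as a game against an adversary \cite{Pud00,AD08}. The new element is the zone, in which the adversary accepts arbitrary and even contradictory literals. An adversary for general resolution cannot afford this, since there any falsified input clause ends the game.

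The rule \rn{reset} concerns the conflict analysis clause. It is different from the rule \rn{restart} of \cite{KG07,MJ11}, which shortens the trail, and we make no claim about the power of that rule.

Two questions remain. First, the exponents in Theorems~\ref{thm:sim} and~\ref{thm:sep} differ by a factor of order $\log\log N$. Second, the sets of tolerated literals in Section~\ref{sec:sim} contain opposite literals, so the simulation may produce tautological clauses. If these are forbidden, our lower bound still holds, but we do not know whether a quasi-polynomial simulation exists.

\section{Conclusions}
\label{sec:concl}

A single chain of \rn{explain} steps with learning refutes every unsatisfiable formula, and we have determined its efficiency up to a doubly logarithmic factor in the exponent. Converting a resolution refutation of size $S$ into a linear one requires length $S^{\Omega(\log S/\log\log S)}$ in the worst case, and length $S^{O(\log S)}$ always suffices. The same bounds hold for the set-of-support strategy. Thus linear resolution is strictly weaker than resolution, but, unlike the other classical refinements, it is not exponentially weaker.

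\end{document}
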